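\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\def\cG{\mathcal G}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cS{\mathcal S}
\def\cK{\mathcal K}\def\cZ{\mathcal Z}\def\cL{\mathcal L}\def\sC{\mathsf C}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\H{\mathbb H}
\def\E{\mathbf E}\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Free boundary dimers in arbitrary domains:\\ analyticity and scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
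We consider dimers on a simply connected piece of the square lattice whose boundary vertices may be left unmatched. We prove that the centred height function converges to the Neumann Gaussian free field in every simply connected domain, for every Carath\'eodory approximation, and for all monomer weights that stay bounded away from $0$ and $\infty$. The weights may vary arbitrarily along the boundary. Berestycki, Lis and Qian obtained this limit in the half-plane with a constant weight $z$. In their setting we also find the optimal range of $z$ in terms of the mesh size $\delta$, namely $\delta^{1/2}\ll z\ll\delta^{-1/2}$. The proof combines an energy estimate, valid near one special choice of boundary weights, with analytic continuation in these weights.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Free boundary dimers}

A \textbf{lattice polygon} is the subgraph $\cG=(V,E)$ of $\Z^2\subset\C$ formed by the vertices and edges lying on or inside a simple cycle $\partial\cG$. A \textbf{monomer-dimer cover} is a set $M$ of disjoint edges of $\cG$ that covers every vertex off $\partial\cG$. The uncovered vertices are \textbf{monomers}. Covers always exist, since one can restrict a perfect matching of $\Z^2$.

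Give each vertex $v$ of $\partial\cG$ a weight $z_v>0$ and each edge $e$ of $\partial\cG$ a weight $w_e>0$. All other edges have weight $1$. The \textbf{free boundary dimer model} is the measure
\[
\mathbf P(M)=\frac1{\cZ}\prod_{e\in M}w_e\prod_{v\text{ monomer}}z_v .
\]
Giuliani, Jauslin and Lieb \cite{GJL} showed that $\cZ$ is a Pfaffian. The centred \textbf{height function} $h$ is defined on the bounded faces, up to a constant, by
\[
h(\text{left of }e)-h(\text{right of }e)=\mathbf 1_{e\in M}-\mathbf P(e\in M),
\]
where $e$ is oriented from its black to its white endpoint.

\subsection{Domains and weights}

The weights are \textbf{$L$-bounded} if all $z_v$ and $w_e$ lie in $[1/L,L]$. The basic example is $z_v\equiv z$, $w_e\equiv1$.

Let $\Omega\subsetneq\C$ be a simply connected domain, possibly unbounded. Given lattice polygons $\cG_\delta$, let $\Omega_\delta$ be the region enclosed by $\delta\,\partial\cG_\delta$. We write $\Omega_\delta\to\Omega$ for \textbf{Carath\'eodory convergence}: each compact subset of $\Omega$ lies in $\Omega_\delta$ for small $\delta$, and $\dist(x,\partial\Omega_\delta)\to0$ for each $x\in\partial\Omega$. We regard the height function as a function $h^\delta$ on $\Omega_\delta$, constant on each face.

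Let $\cD_0(\Omega)$ be the space of smooth real functions with compact support in $\Omega$ and integral zero. Fix a conformal map $\varphi$ from $\Omega$ onto the upper half-plane $\H$. The \textbf{Neumann Gaussian free field} $\Phi^{\rm Neu}_\Omega$ is the centred Gaussian process indexed by $\cD_0(\Omega)$ with covariance kernel
\[
\Gamma_\Omega(x,y)=-\log|\varphi(x)-\varphi(y)|-\log|\varphi(x)-\overline{\varphi(y)}| .
\]
We put $\sigma^2_\Omega(f)=\frac1{2\pi^2}\iint f(x)f(y)\Gamma_\Omega(x,y)$, and define $\sigma_\C^2(f)$ in the same way with the kernel $-\log|x-y|$.

\subsection{Statement of main results}

Berestycki, Lis and Qian \cite{BLQ} constructed an infinite volume measure $\mu_z$ on the half-plane with constant monomer weight $z$. They proved that its height function converges to $\frac1{\sqrt2\pi}\Phi^{\rm Neu}_\H$ \cite[Theorem 1.3]{BLQ}. Our main result requires neither a straight boundary nor constant weights.

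\begin{thm}[Scaling limit in arbitrary domains]\label{T:main}
Fix $L\ge1$. Let $\cG_\delta$ be lattice polygons with $L$-bounded weights such that $\Omega_\delta\to\Omega$. Then for all $f\in\cD_0(\Omega)$,
\[
\E\big[e^{(h^\delta,f)}\big]\to e^{\sigma_\Omega^2(f)/2}\qquad\text{as }\delta\to0 .
\]
In particular, for all $f_1,\dots,f_k\in\cD_0(\Omega)$,
\[
(h^\delta,f_i)_{i=1}^k\to\Big(\frac1{\sqrt2\pi}\Phi^{\rm Neu}_\Omega,f_i\Big)_{i=1}^k
\]
in distribution and in the sense of moments.
\end{thm}

Nothing is assumed about the regularity of $\partial\Omega$ or the microscopic shape of $\partial\cG_\delta$. The graph need not have a perfect matching, and may have an odd number of vertices. The weights need not converge in any sense. The scaling limit of \cite{BLQ} is a special case:

\begin{corollary}[Half-plane]\label{C:half}
The conclusion of Theorem \ref{T:main} holds, with $\Omega=\H$, for every weak limit of models on lattice polygons increasing to $\Z^2\cap\overline\H$ with $L$-bounded weights. For rectangles with $z_v\equiv z$ and $w_e\equiv1$, the limit exists and equals $\mu_z$.
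\end{corollary}

Some bound on the weights is needed. In the half-plane we determine exactly how fast a constant weight may degenerate.

\begin{thm}[Optimal range of the monomer weight]\label{T:range}
Let $h^\delta$ be the height function under $\mu_z$, where $z=z(\delta)>0$. Then $h^\delta\to\frac1{\sqrt2\pi}\Phi^{\rm Neu}_\H$ in finite-dimensional distributions if and only if
\[
z^2/\delta\to\infty\qquad\text{and}\qquad z^2\delta\to0 .
\]
\end{thm}

\subsection{Heuristics and earlier work}

Without monomers, the height function is very sensitive to the microscopic boundary. Convergence to the Dirichlet field was proved for Temperleyan domains by Kenyon \cite{K00,K01}, and for piecewise Temperleyan and hedgehog domains by Russkikh \cite{R18,R21}. See \cite{ADHLM} for the six-vertex model in even domains. Theorem \ref{T:main} says that a free boundary needs no such choice of discretisation.

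The closest earlier result is that of \cite{BLQ}, whose random walk representation is built on a straight boundary with constant weight. Lis, Rey and Ryan \cite{LRR} study a different model, obtained by folding a dimer cover of a symmetric domain; there a Neumann condition arises by reflection. Li \cite{Li} studies Gaussian fluctuations for rail-yard dimers with free boundaries.

Our starting point is the relation between dimers and two independent Ising models, see Dub\'edat \cite{Dub}. It suggests that every polygon carries \textbf{reference weights} for which the model splits into a free and a wired Ising model. We do not use this splitting as such. We use the inequality that comes with it, which is the sub- and superharmonicity of the primitive of the square of an s-holomorphic function, due to Smirnov \cite{Smi} and Chelkak and Smirnov \cite{CS}. This inequality turns out to be stable under small changes of the weights. For s-holomorphicity and primitives of products in the dimer model, see \cite{R18,R21,CLR}.

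To reach all weights we continue analytically, in the tradition of Lee and Yang. Heilmann and Lieb \cite{HL} proved that the partition function does not vanish for complex monomer weights with positive real part. By superposing two covers, a device also found in their work, we show that \emph{the variance of a linear statistic of the height function has nonnegative real part} for complex weights near the real ones. The variances therefore form a normal family.

\subsection{Outline of the paper and structure of proof}

Section \ref{S:an} proves the positivity statement just described. Section \ref{S:K} bounds the inverse Kasteleyn matrix near the reference weights, and Section \ref{S:lim} identifies its subsequential limits up to a holomorphic gauge. Section \ref{S:gff} computes the cumulants, which do not depend on the gauge, and completes the proof of Theorem \ref{T:main}. Section \ref{S:half} treats the half-plane.

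We do not address the conjectures of \cite{BLQ} on level lines. We also leave the following open.

\begin{problem}
Prove convergence to the field with mixed boundary conditions when one boundary arc is free and the other is Temperleyan.
\end{problem}

\section{Analyticity in the boundary weights}\label{S:an}

Fix a nonzero $f\in\cD_0(\Omega)$. Since $\int f=0$, there is a smooth real $1$-form $\alpha=a\,d\bar x+\bar a\,dx$ with compact support in $\Omega$ such that $d\alpha$ is $f$ times the area form. Take $\delta$ so small that the support of $\alpha$ lies well inside $\Omega_\delta$. For an edge $e$ with black end $u$ and white end $v$, put
\[
\theta_e=\int_{\delta u}^{\delta v}\alpha,\qquad X(M)=\sum_{e\in M}\theta_e .
\]
Stokes' theorem on each face gives $(h^\delta,f)=X-\E X$. For complex weights and complex $t$, let
\[
\cZ(z,w,t)=\sum_M e^{tX(M)}\prod_{e\in M}w_e\prod_{v\text{ monomer}}z_v .
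\]

\begin{prop}\label{P:pos}
For every $L$ there is $r(L)>0$ with the following property. Suppose that the complex boundary weights are each within $r(L)$ of those of an $L$-bounded system, and that $|\Im t|<\pi/(4\|f\|_{L^1})$. Then
\[
\cZ\ne0\qquad\text{and}\qquad\Re\,\partial_t^2\log\cZ\ge0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: positive edge weights.} Suppose that the $w_e$ are positive and that the $z_v$ are nonzero with $|\arg z_v|\le\pi/8$. In this step the edges of $\partial\cG$ may also be subdivided into three, with monomers allowed at the new vertices.

Expand $|\cZ|^2$ as a sum over pairs $(M,M')$, where the weight of $M'$ is conjugated. Group the pairs according to the multigraph $\omega=M+M'$. Its components are double edges, isolated vertices, simple loops, and simple paths with both ends on $\partial\cG$. The first two kinds have positive weight.

A loop or path $\gamma$ can be shared between $M$ and $M'$ in two ways, with conjugate weights. Their argument is, up to sign, the sum of $\Im t\int_{\delta\gamma}\alpha$ and, for a path, of one term $\pm\arg z_v$ for each end. Closing a path outside $\Omega_\delta$ and applying Stokes' theorem gives $|\int_{\delta\gamma}\alpha|\le\|f\|_{L^1}$, and the same bound holds for loops. So the argument is less than $\pi/2$ in absolute value, and the two weights have a positive sum. Hence
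\[
|\cZ|^2=\sum_\omega c_\omega\exp\Big(\Re t\sum_{e\in\omega}\theta_e\Big),
\]
with $c_\omega>0$ independent of $\Re t$. Thus $\cZ\neq0$, and $\log|\cZ|$ is convex in $\Re t$. This is the claim.

\emph{Step 2: complex edge weights.} Let $(z^0,w^0)$ be the $L$-bounded system and let $y_0=1/(4L^{3/2})$. Replace each boundary edge $e=uv$ by a path of three edges with positive weights $\beta_e,1,\beta_e$, where $\beta_e=(1+y_0^2)\sqrt{w^0_e}$. Give both new vertices the monomer weight $y_e$ defined by $(1+y_e^2)\sqrt{w_e}=\beta_e$, with $y_e$ close to $y_0$.

Let the variable $\xi_u$, with $\xi_u^2=0$, record that $u$ is covered. The generating polynomial of the path is
\[
1+y_e^2+\beta_ey_e(\xi_u+\xi_v)+\beta_e^2\xi_u\xi_v
=(1+y_e^2)(1+y_e\sqrt{w_e}\,\xi_u)(1+y_e\sqrt{w_e}\,\xi_v)(1+w_e\xi_u\xi_v).
\]
Give each old boundary vertex $v$ the monomer weight $z_v-\sum_{e\ni v}y_e\sqrt{w_e}$. The new partition function is then $\cZ\prod_e(1+y_e^2)$. At $(z^0,w^0)$ all new monomer weights are positive and bounded below in terms of $L$. So Step 1 applies if $r(L)$ is small enough.
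\end{proof}

\section{(Inverse) Kasteleyn matrix}\label{S:K}

\subsection{Dimer representation}

A vertex $v$ has \textbf{class} $k=0,1,2,3$ if $v\equiv0,1,1+i,i$ modulo $2\Z^2$, respectively. Even classes are black. Put $\eta_v=e^{i\pi(2k-1)/8}$, and for neighbours $u,v$ let
\[
K(u,v)=\eta_u\eta_v(v-u).
\]
Explicitly, $K(v,v+1)=(-1)^{\Im v}$ and $K(v,v+i)=-1$. The matrix $K$ is real and antisymmetric, and the product of its entries around any face is $-1$. Its square is the Laplacian on each of the four classes. The whole-plane coupling function $K^{-1}$ is antisymmetric and $2\Z^2$-periodic. It vanishes on pairs of equal colour, and otherwise \cite{K97,K00}
\begin{equation}\label{plane}
K^{-1}(v,u)=\frac1\pi\Re\frac{\bar\eta_u\bar\eta_v}{v-u}+O(|v-u|^{-2}).
\end{equation}

Let $K_\cG(u,v)=w_{uv}K(u,v)$ on the edges of $\cG$. List $\partial\cG$ counterclockwise as $v_1,\dots,v_n$, with $n$ even, and put $\sigma_j=K(v_j,v_{j+1})$. The Kasteleyn condition gives $\prod_j\sigma_j=(-1)^{|V|+1}$.

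We use a variant of the bijection in \cite{GJL}. Draw a \textbf{ring} $v_1^-,v_1^+,\dots,v_n^-,v_n^+$ around $\cG$, and extend $K_\cG$ to an antisymmetric matrix $A$ by
\[
A(v_j,v_j^\pm)=\pm z_{v_j},\qquad A(v_j^+,v_j^-)=1,\qquad A(v_j^+,v_{j+1}^-)=\sigma_j .
\]
If $|V|$ is odd, subdivide the edge $v_n^+v_1^-$ by a further ring vertex $v^*$, with $A(v_n^+,v^*)=1$ and $A(v^*,v_1^-)=\sigma_n$. The counterclockwise product of signs around each bounded face is $-1$, so $A$ is a Kasteleyn matrix.

Each cover of $\cG$ extends in exactly two ways to a perfect matching of the augmented graph. Indeed, the state of the edge leading from one triangle to the next must switch exactly at the monomers and at $v^*$, and the number of monomers has the parity of $|V|$. By Kasteleyn's theorem \cite{Kas}, $A$ is invertible, edge correlations are Pfaffians of $\sC=A^{-1}$, and for real $t$
\begin{equation}\label{laplace}
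\E e^{tX}=\det(1+\sC B_t)^{1/2},\qquad B_t(u,v)=(e^{t\theta_{uv}}-1)K(u,v).
\end{equation}

\begin{lemma}\label{L:ring}
If $A\psi=0$ on the ring, then $\psi(v_{j+1}^-)=\sigma_j\psi(v_j^+)$ for all $j$, and for $v\in\partial\cG$
\begin{equation}\label{bc}
z_v\psi(v)=\psi(v^+)+\psi(v^-),\qquad A\psi(v)=K_\cG\psi(v)+z_v\big(\psi(v^+)-\psi(v^-)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $d_j=\psi(v_j^-)-\sigma_{j-1}\psi(v_{j-1}^+)$. For $|V|$ even, adding the equations at $v_j^-$ and $v_j^+$ gives $d_{j+1}=-\sigma_jd_j$. Since $\prod\sigma_j=-1$, we get $d\equiv0$.

For $|V|$ odd, put $d_*=\psi(v^*)-\psi(v_n^+)$. The equation at $v^*$ is $d_1=0$. The recursion holds for $2\le j\le n-1$, while $j=1$ and $j=n$ give $d_2=\sigma_1\sigma_nd_*$ and $d_n=-d_*$. The recursion then gives $d_n=d_*$, so $d_*=0$ and $d\equiv0$.

Now \eqref{bc} consists of the equations at $v^-$ and $v$.
\end{proof}

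\subsection{Cells and holes}

We identify faces of $\Z^2$ with their centres. A face is a \textbf{cell} if its lower left corner is black, and a \textbf{hole} otherwise. A hole $P$ has \textbf{sign} $\tau_P=+1$ or $-1$ according as this corner has class $1$ or $3$. Each edge borders one cell and one hole. Each vertex lies in two cells and in two holes of opposite signs.

For an edge $uv$ let $\rho(u,v)=\sqrt2\Re(\bar\eta_u\eta_v)$. This is $-1$ if the classes are $0$ and $3$, and $+1$ otherwise. So the product of $\rho$ around any face is $-1$.

Suppose that the edge $u\to v$ has the hole $P$ on its left and the cell $Q$ on its right. Inspection of the eight kinds of edges gives
\begin{equation}\label{sign}
K(u,v)=\tau_P\,\rho(u,v).
\end{equation}
Moreover, if $R\in\C$ and $r(\cdot)=\Re(\bar\eta_\cdot R)$, then
\begin{equation}\label{square}
\frac{\tau_P}{\sqrt2}(Q-P)R^2=r(u)^2-r(v)^2+i\big[r(u)^2+r(v)^2-2\sqrt2\,\rho(u,v)r(u)r(v)\big].
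\end{equation}
To check this, choose $\lambda$ with $\lambda^2=\rho(u,v)\eta_u\eta_v$. Then $\eta_u^2=e^{i\pi/4}\lambda^2$ and $\eta_v^2=e^{-i\pi/4}\lambda^2$, and the right side equals $-i\bar\lambda^2R^2/\sqrt2$. By \eqref{sign}, $\bar\lambda^2=i\tau_P(Q-P)$.

Diagonalising the antiperiodic shift shows that, for real $y_0,\dots,y_m$ with $y_m=-y_0$,
\begin{equation}\label{form}
\sum_{k=1}^m\big(y_{k-1}^2+y_k^2-2\sqrt2\,y_{k-1}y_k\big)\ge2\Big(1-\sqrt2\cos\frac\pi m\Big)\sum_{k=1}^my_k^2 .
\end{equation}
The constant is zero for $m=4$ and \emph{positive} for $m\le3$.

Let $R$ be a finitely supported complex function on cells, and write $r_Q(v)=\Re(\bar\eta_vR(Q))$. With $Q,Q'$ the two cells at $v$, define
\[
d_R(v)=|r_Q(v)-r_{Q'}(v)|\,\big(|R(Q)|+|R(Q')|\big),\qquad
m_P(R)=\frac{\tau_P}{\sqrt2}\sum_{Q\sim P}(Q-P)R(Q)^2 .
\]
Each cell lies between two opposite holes of each sign. Therefore
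\begin{equation}\label{zero}
\sum_{P:\,\tau_P=\tau}m_P(R)=0\qquad(\tau=\pm1).
\end{equation}

\begin{lemma}\label{L:int}
For every hole $P$, both $|\Re m_P|$ and $-\Im m_P$ are at most $C\sum_{v\in P}d_R(v)$. Moreover, for every ball $\mathcal B$ of radius $\ell\ge1$,
\[
\sum_P|m_P|\le C\sum_vd_R(v),\qquad\sum_{Q\in\mathcal B}|R(Q)|^2\le C\ell\sum_vd_R(v).
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Sum \eqref{square} over the four edges of $P$. Suppose first that $r_Q(v)=r_{Q'}(v)$ at the four vertices. Then the real part telescopes. After absorbing the signs $\rho$ into the variables, the imaginary part is the form in \eqref{form} with $m=4$, so it is nonnegative. In general, making the two values at $v$ equal changes the sum by at most $Cd_R(v)$. This proves the first claim, and \eqref{zero} then gives the bound on $\sum|m_P|$.

The sum $\sum_{P\sim Q}\overline{(P-Q)}\,\sqrt2\,\tau_Pm_P$ is the Laplacian of $R^2$ on $Q+2\Z^2$. The gradient of the potential kernel is $O(1/|x|)$ \cite[Section 4.4]{LL}. Summation by parts therefore gives $|R(Q)|^2\le C\sum_P|m_P|/|P-Q|$. It remains to sum over $Q\in\mathcal B$.
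\end{proof}

Now let $\psi$ be a real function on $V$. For a cell $Q$ of $\cG$ put
\[
F(Q)=\sum_{v\in Q\text{ black}}\eta_v\psi(v),\qquad G(Q)=\sum_{v\in Q\text{ white}}\eta_v\psi(v),\qquad R^\tau=F+\tau G ,
\]
and set these to zero on all other cells. The \textbf{energy} of a hole is $\cE_P=\Im m_P(R^{\tau_P})$. By \eqref{zero}, $\sum_P\cE_P=0$.

Let $\nu_\tau(v)$ be $1$ for black $v$ and $\tau$ for white $v$. Let $\hat\psi_Q(v)=2^{-1/2}\sum_{u\in Q,\,u\sim v}\rho(u,v)\psi(u)$. Let $\tau(Q,v)$ be the sign of the hole that precedes $Q$ counterclockwise around $v$. The definitions and \eqref{sign} give
\begin{equation}\label{proj}
r^\tau_Q(v)=\nu_\tau(v)\big(\psi(v)+\tau\hat\psi_Q(v)\big),\qquad
\sum_{u\in Q}K(v,u)\psi(u)=-\sqrt2\,\tau(Q,v)\hat\psi_Q(v).
\end{equation}
Since $\tau(Q',v)=-\tau(Q,v)$, at an interior vertex we have
\begin{equation}\label{shol}
|r_Q^\tau(v)-r_{Q'}^\tau(v)|=|K\psi(v)|/\sqrt2 .
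\end{equation}

\subsection{Reference weights and the energy estimate}

A boundary vertex has \textbf{type} $0$, $1$ or $2$ according to the number of cells of $\cG$ that contain it. A boundary edge is \textbf{weak} if its cell is not a face of $\cG$. The reference weights are
\[
z_v=1,\ 2^{1/4},\ 0\quad\text{for types }0,1,2,\qquad w_e=0\text{ for weak }e,\qquad w_e=1\text{ otherwise}.
\]
Positive weights are \textbf{$\eps$-close} if each is within $\eps$ of its reference value.

Let $N(\psi)^2$ be the sum of $\psi^2$ over the vertices $v^\pm$, the vertices of $\partial\cG$, and the vertices of all cells of $\cG$ that meet $\partial\cG$.

\begin{prop}\label{P:energy}
There are absolute constants $\eps_0\in(0,1/2)$ and $c>0$ such that the following holds. Let $\cG$ have more than one bounded face, and $\eps_0$-close weights. Suppose that $A\psi=0$ on the ring and within distance $2$ of $\partial\cG$. Then
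\[
\sum_{P\text{ meets }\partial\cG}\cE_P\ge cN(\psi)^2 .
\]
\end{prop}

\begin{proof}
Let the weights be $\eps$-close with $\eps\le1/2$, and write $N=N(\psi)$. Let $N_v^2$ be the part of $N^2$ coming from within distance $10$ of $v$, so that $\sum_vN_v^2\le CN^2$. Near a boundary vertex $v$, we write $\approx$ for equality up to $C\eps N_v$.

\emph{Step 1: vertices.} We apply \eqref{bc} and \eqref{proj} to each type.
\begin{itemize}
\item Type $0$. Only one face of $\cG$ contains $v$, and it is a hole. Both edges at $v$ are weak, so $\psi(v^+)\approx\psi(v^-)$.
\item Type $2$. Both boundary edges at $v$ border the same hole, which lies outside $\cG$. We get $\psi(v^+)\approx-\psi(v^-)$ and $r_Q^\pm(v)\approx r_{Q'}^\pm(v)$.
\item Type $1$, with cell $Q$. The outgoing boundary edge borders the hole of sign $\tau=\tau(Q,v)$, and the incoming one borders the other hole. We get
\[
\psi(v^+)+\psi(v^-)\approx2^{1/4}\psi(v),\qquad\psi(v^+)-\psi(v^-)\approx2^{1/4}\tau\hat\psi_Q(v).
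\]
Equivalently,
\begin{equation}\label{leg}
2^{3/4}\nu_{\pm\tau}(v)\psi(v^\pm)\approx r_Q^{\pm\tau}(v).
\end{equation}
\end{itemize}

\emph{Step 2: runs.} The vertices of type $1$ cut $\partial\cG$ into \textbf{runs}. All edges of a run border the same hole $P$, and there are at most three of them. If $P$ is a face of $\cG$, the edges are weak and the intermediate vertices have type $0$. Otherwise the edges border cells of $\cG$ and the intermediate vertices have type $2$.

Let $\tau=\tau_P$. For an edge of the run, \eqref{sign} gives $\sigma_j=\tau\rho$ in the first case and $\sigma_j=-\tau\rho$ in the second. Also $\nu_\tau(v_j)\nu_\tau(v_{j+1})=\tau$. Follow $\nu_\tau\psi(v^\pm)$ along the run, using Lemma \ref{L:ring} and Step 1. For a run from $u$ to $v$, with $\Pi$ the product of $\rho$ over its edges, \eqref{leg} yields
\begin{equation}\label{close}
r^\tau(v)\approx\begin{cases}\ \ \Pi\,r^\tau(u)&\text{if $P$ is a face of $\cG$,}\\-\Pi\,r^\tau(u)&\text{otherwise.}\end{cases}
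\end{equation}
Here $r^\tau$ is evaluated in the unique cell of $\cG$ at $u$ or $v$.

\emph{Step 3: holes with an edge on $\partial\cG$.} By \eqref{square}, $\cE_P$ is a sum of one quadratic term for each cell of $\cG$ adjacent to $P$. At a vertex shared by two of these cells, the two values of $r^{\tau_P}$ agree up to the allowed error, by Step 1 or \eqref{shol}.

If $P$ is outside $\cG$, the terms are grouped by runs. By \eqref{close}, each group is the form \eqref{form} with $m\le3$. If $P$ is a face of $\cG$, then \eqref{close} identifies the two ends of each run of weak edges. The product of $\rho$ around $P$ is $-1$, so all the terms together again give \eqref{form} with $m\le3$.

These forms are positive definite, and the values of $r_Q$ at two adjacent vertices determine $R(Q)$. Summing over the holes of this step, we obtain
\[
\sum_P\cE_P\ge cN_0^2-C\eps^2N^2,\qquad\text{where }N_0^2=\sum_P\sum_{Q\sim P}|R^{\tau_P}(Q)|^2 .
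\]

Any other hole meeting $\partial\cG$ has either no adjacent cell in $\cG$, or four. In the first case $\cE_P=0$. In the second, its vertices are interior or of type $2$. By Lemma \ref{L:int} and Step 1, the total energy of these holes is at least $-C\eps N^2$.

\emph{Step 4: $N_0$ controls $N$.} If $Q$ contains a vertex of type $1$, then both $R^+(Q)$ and $R^-(Q)$ occur in $N_0$, and they determine $\psi$ on $Q$. Any other cell of $\cG$ meeting $\partial\cG$ borders the middle edge of a run of length three. By Step 1 its values $R^\pm$ are controlled by those of the two neighbouring cells in the run. The ring values are controlled by \eqref{leg} and propagation along runs. At vertices of type $0$, $\psi$ is controlled by the first equation in \eqref{bc}.

Thus $N^2\le CN_0^2+C\eps^2N^2$. Together with Step 3, this proves the claim for small $\eps$.
\end{proof}

\subsection{A priori estimate on the coupling function}

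From now until the end of Section \ref{S:cum}, we assume that $\Omega_\delta\to\Omega$ and that the weights are $\eps_0$-close. Write $A^{-1}=K^{-1}+\Theta$ on $V\times V$.

\begin{prop}\label{P:apriori}
Let $\cK\subset\Omega$ be compact. Then $\Theta(v,u)=O(\delta)$ uniformly for $\delta u,\delta v\in\cK$. Moreover, let $\psi$ be a combination, with bounded coefficients, of a bounded number of columns $A^{-1}(\cdot,u)$ with $\delta u\in\cK$. Then there is a compact $\cK'\subset\Omega$ such that
\[
N(\psi)^2=O(\delta),\qquad\sum_{P:\,\delta P\notin\cK'}|m_P(R^\pm)|=O(\delta).
\]
\end{prop}

\begin{proof}
Let $\chi$ be smooth, compactly supported in $\Omega$, and equal to $1$ near $\cK$. Let $\psi_0$ be the same combination of columns of $K^{-1}$, and put $\psi'=\psi-\chi(\delta\,\cdot)\psi_0$. By \eqref{plane}, $A\psi'=O(\delta^2)$, and $A\psi'$ vanishes away from the support of $\nabla\chi$.

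In this proof, let $R^\pm$ and $\cE_P$ refer to $\psi'$. Let $Y^2$ be the sum of $|R^+|^2+|R^-|^2$ over a ball of radius $O(1/\delta)$ that contains a neighbourhood of the support of $\chi(\delta\,\cdot)$. Let $S$ be the sum of $d_{R^+}+d_{R^-}$ over the interior vertices. Then \eqref{shol} and Cauchy--Schwarz give $S\le C\delta Y$.

Since $\sum_P\cE_P=0$, Lemma \ref{L:int} and Proposition \ref{P:energy} give $N(\psi')^2\le CS$. The boundary vertices contribute at most $CN(\psi')^2$ to $\sum_vd_{R^\pm}(v)$. Hence $\sum_vd_{R^\pm}(v)\le C\delta Y$. The last bound of Lemma \ref{L:int} now gives $Y^2\le CY$, so $Y\le C$.

The two displayed estimates follow, because $\psi'=\psi$ outside the support of $\chi$. Finally, take a single column. Near $\cK$ we have $\psi'=\Theta(\cdot,u)$, which is harmonic on each class and has $\ell^2$ norm $O(1)$. The mean value inequality gives $\Theta=O(\delta)$.
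\end{proof}

\section{Scaling limit of the coupling function}\label{S:lim}

\subsection{Subsequential limits}

On each pair of classes, $\Theta$ is harmonic in both variables. By Proposition \ref{P:apriori} we may pass to a subsequence along which $\delta^{-1}\Theta$ and its discrete derivatives converge locally uniformly on $\Omega\times\Omega$, for each pair of classes.

We encode four real functions, one for each class, by a pair $(F,G)$ of complex functions: the value at $v$ is $\Re(\bar\eta_vF(\delta v))$ for black $v$, and $\Re(\bar\eta_vG(\delta v))$ for white $v$. For smooth $F$ and $G$, applying $K$ gives, up to $O(\delta^2)$,
\[
4\delta\Re(\eta_v\bar\partial G)\quad\text{at black }v,\qquad4\delta\Re(\eta_v\bar\partial F)\quad\text{at white }v .
\]
So the limits of $\delta^{-1}\Theta(\cdot,u)$ are pairs of holomorphic functions.

Let $\delta u\to y$, with $u$ of a fixed class. By \eqref{plane}, $\delta^{-1}A^{-1}(\cdot,u)$ converges to a meromorphic pair whose only pole is simple and located at $y$. Its residues are $(\bar\eta_u/\pi,0)$ if $u$ is white, and $(0,\bar\eta_u/\pi)$ if $u$ is black.

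Let $\cS$ be the real span of all these pairs. For every $y\in\Omega$ and $(p,q)\in\C^2$, it contains a pair with residues $(p,q)$ at $y$ and no other pole, depending real-linearly on $(p,q)$.

\subsection{Boundary conditions}

\begin{prop}\label{P:bc}
Let $(F,G)\in\cS$.
\begin{enumerate}
\item[(a)] $\Re\oint FG\,dx\ge0$ for a counterclockwise loop around all the poles.
\item[(b)] Outside a compact subset of $\Omega$, the function $\Im\int FG\,dx$ has a single-valued branch that tends to $0$ as $x$ leaves every compact subset of $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi$ be the combination of columns for which $\psi/\delta$ converges to $(F,G)$. Away from the poles, the discrete functions $R^\pm/\delta$ converge to $F\pm G$.

(a) Let $0\le\chi\le1$ be smooth, compactly supported in $\Omega$, and equal to $1$ near the poles. By Proposition \ref{P:energy}, Lemma \ref{L:int} and \eqref{shol},
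\[
\sum_P(1-\chi(\delta P))\cE_P\ge0 .
\]
Regroup this sum by cells. In each $2\times2$ block and for each sign $\tau$, one cell has its holes of sign $\tau$ to the left and right, and the other has them above and below. As $(F+G)^2-(F-G)^2=4FG$, the sum equals
\[
2\sqrt2\,\delta\int_\Omega\Im(FG\,\bar\partial\chi)+o(\delta)=\sqrt2\,\delta\Re\oint FG\,dx+o(\delta).
\]

(b) \emph{Step 1: a discrete primitive.} Consider the flow $J(u,v)=\psi(u)K_\cG(u,v)\psi(v)$. It has no divergence at interior vertices other than the sources. By \eqref{bc}, its divergence at $v\in\partial\cG$ is $\psi(v^-)^2-\psi(v^+)^2$. Also $\psi(v_{j+1}^-)^2=\psi(v_j^+)^2$.

Hence there is a function $H$ on the faces outside a fixed topological disc containing the poles, with
\[
H(\text{left})-H(\text{right})=J(u,v),\qquad H=\psi(v_j^+)^2\ \text{ on the outer side of }v_jv_{j+1}.
\]
If $\psi_k$ denotes the value at the corner of class $k$ of a cell $Q$, then
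\[
F(Q)G(Q)=\psi_0\psi_1-\psi_2\psi_3+i(\psi_0\psi_3+\psi_1\psi_2).
\]
Therefore the increment of $H$ across $Q$, starting from an adjacent hole $P$, is $\Im\big((Q-P)F(Q)G(Q)\big)$. In particular the Laplacian of $H$ on holes of a given sign satisfies
\[
|\Delta H(P)|\le|m_P(R^+)|+|m_P(R^-)| .
\]

\emph{Step 2: a random walk.} Take a closed smooth topological disc $\mathcal O\subset\Omega$ whose interior contains the previous disc and the set $\cK'$ of Proposition \ref{P:apriori}. Let $U$ be the set of holes of sign $+1$ that lie outside $\mathcal O/\delta$ and have four interior vertices. Run simple random walk with steps of length $2$ until it leaves $U$, and let $g$ be its Green's function.

The last step either enters $\mathcal O/\delta$, or crosses a cell towards a hole with a vertex $v\in\partial\cG$. In the second case, the value of $H$ on the far side of that cell differs from $\psi(v^+)^2$ by at most four terms $J(v,u)$. So these exit values have total absolute sum at most $CN(\psi)^2$.

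Let $e(P)$ be $|\Delta H(P)|$ plus the absolute exit values of this second kind reached from $P$. Optional stopping gives
\begin{equation}\label{rw}
\Big|H(P_0)-\mathbb E_{P_0}\big[H(\text{exit});\text{ exit into }\mathcal O/\delta\big]\Big|\le\sum_{P\in U}g(P_0,P)e(P).
\end{equation}
By Proposition \ref{P:apriori}, $\sum_Pe(P)=O(\delta)$. On compact subsets of $\Omega$ we have $e(P)=o(\delta^3)$ uniformly on $U$. Indeed $\delta^{-3}m_P(R^\pm)$ converges to a multiple of $\bar\partial(F\pm G)^2=0$.

\emph{Step 3: a hitting estimate.} Let $\mathcal B\subset\Omega$ be compact and let $\eps>0$. We claim that there is a compact $\cK\subset\Omega$ such that, for small $\delta$, the walk started outside $\cK/\delta$ reaches $\mathcal B/\delta$ before it is stopped with probability at most $\eps$.

Take for $\cK$ the closure of the component containing $\mathcal B$ of
\[
\{x\in\Omega:\dist(x,\partial\Omega)>\varsigma,\ |x|<1/\varsigma\},
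\]
with $\varsigma$ small. The rescaled walk must pass next to a point $x\in\partial\cK$. Either $\dist(x,\partial\Omega_\delta)\le2\varsigma$ or $|x|=1/\varsigma$. The complement of $\Omega_\delta$ is connected and unbounded, and it comes within bounded distance of $0$. In both cases the walk must therefore cross at least $c\log(1/\varsigma)$ dyadic annuli which this complement also crosses. In each of them it makes a loop around the annulus, and is thus stopped, with probability bounded below. This proves the claim.

\emph{Step 4: conclusion.} Let $\delta P_0\to x\in\Omega\setminus\mathcal O$. The walk is stopped on $\mathcal O/\delta$, so $g(P_0,P)\le C+C\log_+(1/(\delta|P-P_0|+\delta))$. Thus any compact set contributes $o(\delta)$ to the right side of \eqref{rw}. By symmetry of $g$ and Step 3, applied to a small disc around $x$, we have $g(P_0,P)\le C_x\eps$ outside a large compact set. So the right side of \eqref{rw} is $o(\delta)$.

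On compact sets where it is defined, $H=c_\delta+O(\delta)$ for a constant $c_\delta$, by the formula for its increments. Choose $x$ so that the walk exits into $\mathcal O/\delta$ with probability at most $1/2$. Then \eqref{rw} gives $c_\delta=O(\delta)$. Along a further subsequence, $H/\delta$ converges to a branch of $\frac12\Im\int FG\,dx$. By \eqref{rw} and Step 3 with $\mathcal B=\mathcal O$, this branch is at most $C\eps$ in absolute value outside a compact set.
\end{proof}

\subsection{Identification up to a gauge}

We transport $\cS$ to $\H$ by the rule $F\mapsto(F\circ\varphi^{-1})\sqrt{(\varphi^{-1})'}$, and likewise for $G$. By Proposition \ref{P:bc} and Schwarz reflection across $\R\cup\{\infty\}$, every $(F,G)\in\cS$ has the following properties:
\begin{equation}\label{rat}
\begin{gathered}
FG\text{ extends to a rational function that is finite and real on }\R,\\
FG=O(\zeta^{-2})\text{ at infinity},\qquad\int_\R FG\ge0 .
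\end{gathered}
\end{equation}
By polarisation, $FG'+F'G$ has the same properties, except positivity, for any two pairs in $\cS$.

\begin{prop}\label{P:gauge}
There is a nonvanishing holomorphic function $\gamma$ on $\H$ with the following property. For each $(F,G)\in\cS$ there is a rational function $\hat F$, without real poles and vanishing at infinity, such that
\[
F(\zeta)/\gamma(\zeta)=\hat F(\zeta),\qquad G(\zeta)\gamma(\zeta)=\overline{\hat F(\bar\zeta)} .
\]
\end{prop}

\begin{proof}
Let $(F_p,G_p)$ be the pair with residues $(p,0)$ at $i$. By \eqref{rat},
\[
F_pG_p=\frac{c(p)}{\zeta^2+1},
\]
where $c$ is a nonnegative quadratic form on $\C\simeq\R^2$. Write $c(p,p')$ for its polarisation.

We first show that $c$ is positive definite. Suppose that $c(p_0)=0$ with $p_0\neq0$. Then $G_{p_0}=0$, and $c(p_0,p)=0$ for all $p$. Hence $F_{p_0}G_p=0$, so $G_p=0$ for all $p$.

Let $(F',G')$ have residues $(0,1)$ at $y\neq i$. The pair $(F_p,0)$ is null for the nonnegative form $\int_\R FG$, so $\int_\R F_pG'=0$. By the residue theorem, $pG'(i)+F_p(y)=0$. As $y$ is arbitrary, $F_p$ is complex-linear in $p$. But then $F_1G'$ and $iF_1G'$ are both real on $\R$, so $F_1G'\equiv0$. This is impossible, since each factor has a pole.

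For $\lambda\in\C$ we have
\[
(F_i-\lambda F_1)(G_i-\lambda G_1)=\frac{c(i)-2\lambda c(1,i)+\lambda^2c(1)}{\zeta^2+1}.
\]
So $F_i/F_1$ takes its values among the two roots of the numerator. It is therefore constant, and equal to $i$ by the residues. The roots are then $\pm i$, so $c(i)=c(1)$ and $G_i=-iG_1$. Hence $F_p=pF_1$ and $G_p=\bar pG_1$.

Put $\gamma=(\zeta-i)F_1/\sqrt{c(1)}$. It has no zero because $c(1)>0$. Replace every pair by $(F/\gamma,G\gamma)$, which preserves \eqref{rat}. Now $\cS$ contains $(p/(\zeta-i),\bar p/(\zeta+i))$ for all $p$. So for any $(F,G)\in\cS$ and any $p$, the function
\[
\frac{pG}{\zeta-i}+\frac{\bar pF}{\zeta+i}
\]
is rational, finite and real on $\R$, and $O(\zeta^{-2})$. Taking $p=1$ and $p=i$ shows that $F$ and $G$ are rational, have no real poles, vanish at infinity, and are conjugate on $\R$.
\end{proof}

\section{Convergence to the Neumann Gaussian free field}\label{S:gff}

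\subsection{Cumulants of the height function}\label{S:cum}

Let $\kappa_k$ be the $k$th cumulant of $X$, and let $B(u,v)=\theta_{uv}K(u,v)$. Suppose that $\psi$ is encoded by the constant pair $(p,q)$. Since $\theta_e=2\delta\Re(\bar a\,(v-u))+O(\delta^2)$ for $e$ with black end $u$ and white end $v$, we have, up to $O(\delta^2)$,
\begin{equation}\label{Bact}
B\psi(v)=4\delta\Re(\eta_va\,q)\quad\text{at black }v,\qquad B\psi(v)=-4\delta\Re(\eta_va\,p)\quad\text{at white }v .
\end{equation}
Let $\cL u=4\Im(a\,\partial u)$ for real $u$, so that $\int fu=-\int\cL u$.

\begin{lemma}\label{L:cum}
Suppose that \eqref{laplace} holds with $\sC=K^{-1}+\Theta$, where $\delta^{-1}\Theta$ converges locally uniformly to a continuous limit for each pair of classes. Then the $\kappa_k$ with $k\ge2$ have finite limits, which depend only on $\alpha$ and the limit of $\delta^{-1}\Theta$. More precisely,
\begin{align*}
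\kappa_k&=\tfrac12(-1)^{k-1}(k-1)!\,\tr(\sC B)^k+o(1)\qquad(k\ge3),\\
\kappa_2&=\sigma_\C^2(f)-\tr(K^{-1}B\Theta B)-\tfrac12\tr(\Theta B)^2+o(1),
\end{align*}
and these traces converge to the corresponding integrals.
\end{lemma}

\begin{proof}
Expand the logarithm of \eqref{laplace} in $t$. The cumulant $\kappa_k$ is a combination of traces of $j\le k$ factors $\sC B^{(l)}$, where $B^{(l)}(u,v)=\theta_{uv}^lK(u,v)=O(\delta^l)$ and the exponents $l$ add up to $k$.

We have $\sC(u,v)=O(1/(1+|u-v|))$ on the relevant region. The cyclic product $\prod_{i=1}^j|x_i-x_{i+1}|^{-1}$ is locally integrable for $j\ge3$. So a trace with $j$ factors is $O(\delta^{k-j})$ if $j\ge3$, and $O(\delta^{k-2}\log(1/\delta))$ if $j\le2$. For $k\ge3$ only $j=k$ survives, and this trace converges by dominated convergence.

For $k=2$ we have $\kappa_2=\frac12\tr(\sC B^{(2)})-\frac12\tr(\sC B)^2$. The same expression with $K^{-1}$ in place of $\sC$ is the variance $V_\delta$ of $X$ for dimers on $\Z^2$. The difference consists of $\frac12\tr(\Theta B^{(2)})=O(\delta)$ and the two stated traces. These are dominated by the kernel $C/|x-y|$, so they converge.

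It remains to see that $V_\delta\to\sigma_\C^2(f)$. This is the second moment in de Tili\`ere's theorem \cite{dT}; we give a short argument for our normalisation. Group the edges by the $2\times2$ block containing their black end. By \eqref{plane}, \eqref{Bact} and periodicity, the contributions to $X$ of two blocks at $x$ and $y=x+2\delta n$ have covariance
\[
(4\delta^2)^2\Lambda(x,y)\mathbf 1_{n\ne0}+\delta^2b_n(a(x),a(y))+O\big(\delta^3(1+|n|)^{-2}\big).
\]
Here the $b_n=O((1+|n|)^{-3})$ are real bilinear forms independent of $\delta$ and $\alpha$, and
\[
\Lambda(x,y)=\frac2{\pi^2}\Re\frac{a(x)a(y)}{(x-y)^2}=\frac1{2\pi^2}\cL_x\cL_y(-\log|x-y|).
\]
The sum of the first terms tends to the principal value of $\iint\Lambda$, because $n^{-2}$ sums to zero over punctured discs. Integrating by parts, this principal value is $\sigma_\C^2(f)$ plus a multiple of $\int|a|^2$. Thus $V_\delta\to\sigma_\C^2(f)+\int b(a)$, for a quadratic form $b$ independent of $\alpha$.

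If $\alpha=d\lambda$ for a real test function $\lambda$, then $X$ is constant and $f=0$. So $\int b(\bar\partial\lambda)=0$ for all such $\lambda$. By Fourier transform, $b=0$.
\end{proof}

\begin{prop}\label{P:close}
If the weights are $\eps_0$-close, then $\kappa_2\to\sigma^2_\Omega(f)$ and $\kappa_k\to0$ for all $k\ge3$.
\end{prop}

\begin{proof}
It suffices to work along a subsequence as in Section \ref{S:lim}. For $x\ne y$, define a real-linear map $T(x,y)$ of $\C^2$ as follows. It sends $(p,q)$ to the value at $x$ of the pair in $\cS$ with residues $\pi^{-1}a(y)(-p,q)$ at $y$. By \eqref{Bact}, the part of $A^{-1}B$ that maps a block at $y$ to a block at $x$ is $4\delta^2(T(x,y)+o(1))$. Hence, for $k\ge3$,
\begin{equation}\label{trace}
\tr(A^{-1}B)^k\to\int_{\Omega^k}\tr_\R\,T(x_1,x_2)\cdots T(x_k,x_1).
\end{equation}

The integrand is conformally covariant as a density, when $\alpha$ is transported as a $1$-form. It is also unchanged by the gauge $\gamma$, which only conjugates $T$. So we may assume that $\Omega=\H$ and $\gamma=1$ in Proposition \ref{P:gauge}.

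Use the coordinates $(F,\bar G)=(\hat F(\zeta),\hat F(\bar\zeta))$. Put $\hat a(\zeta)=-a(\zeta)$ and $\hat a(\bar\zeta)=\overline{a(\zeta)}$ for $\zeta\in\H$. Then $T(x,y)$ is complex-linear, with entries
\[
\frac{\hat a(\zeta')}{\pi(\zeta-\zeta')},\qquad\zeta\in\{x,\bar x\},\quad\zeta'\in\{y,\bar y\}.
\]
The integral in \eqref{trace} is therefore
\[
2\Re\int_{\C^k}\prod_{j=1}^k\frac{\hat a(\zeta_j)}{\pi(\zeta_j-\zeta_{j+1})} .
\]
This vanishes after symmetrisation, as in \cite{K01}. Indeed, fix a cyclic order of $\zeta_1,\dots,\zeta_{k-1}$. Inserting $\zeta_k$ between consecutive points $\zeta_j,\zeta_l$ multiplies the product of the Cauchy factors by $(\zeta_j-\zeta_k)^{-1}-(\zeta_l-\zeta_k)^{-1}$. These multipliers sum to zero around the cycle.

For $k=2$, the same entries give, in $\H$,
\[
-\tfrac12\tr_\R T(x,y)T(y,x)=\frac2{\pi^2}\Re\Big[\frac{a(x)a(y)}{(x-y)^2}-\frac{a(x)\overline{a(y)}}{(x-\bar y)^2}\Big]=\frac1{2\pi^2}\cL_x\cL_y\Gamma_\H(x,y).
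\]
By covariance the outer equality holds in $\Omega$, with $\Gamma_\Omega$. The corresponding kernel for $K^{-1}$ is $\Lambda$. Lemma \ref{L:cum} thus gives
\[
\kappa_2\to\sigma_\C^2(f)+\frac1{2\pi^2}\iint\cL_x\cL_y\big(\Gamma_\Omega(x,y)+\log|x-y|\big).
\]
The function in brackets is smooth. Integration by parts shows that the limit is $\sigma_\Omega^2(f)$.
\end{proof}

\subsection{Arbitrary weights}

\begin{proof}[Proof of Theorem \ref{T:main}]
Interpolate linearly between the reference weights of $\cG_\delta$, at $s=0$, and the given weights, at $s=1$. Put $s_0=\eps_0/(L+2)$. The weights are positive and $\eps_0$-close for $0<s\le s_0$. They are $(2L/s_0)$-bounded for $s_0/2\le s\le1$.

By Proposition \ref{P:pos}, there is a connected complex neighbourhood $\mathcal U$ of $[s_0/2,1]$, independent of $\delta$, such that
\[
\Psi_\delta(s,t)=\partial_t^2\log\cZ_\delta(s,t)
\]
is holomorphic with nonnegative real part on $\mathcal U\times\{|\Im t|<\pi/(4\|f\|_{L^1})\}$.

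For real $s$, the derivative $\partial_t^j\Psi_\delta(s,0)$ is the cumulant $\kappa_{j+2}$. By Proposition \ref{P:close}, $\Psi_\delta(s_0,0)$ is bounded. So the $\Psi_\delta$ form a normal family. By the same proposition, any subsequential limit equals $\sigma_\Omega^2(f)$ for $s\in[s_0/2,s_0]$ and all $t$. By the identity theorem it is constant.

Thus $\Psi_\delta(1,t)\to\sigma^2_\Omega(f)$ locally uniformly in $t$. Integrating twice gives $\log\E e^{t(X-\E X)}\to t^2\sigma_\Omega^2(f)/2$ for all real $t$. The remaining statements follow by taking linear combinations of test functions.
\end{proof}

\section{Infinite volume limit in the half-plane}\label{S:half}

\subsection{Identification of the measure}

Fix $z>0$, and let $K_+$ be the restriction of $K$ to $\Z^2\cap\overline\H$. Call a real antisymmetric kernel $\sC$ \textbf{admissible} if the following holds for each $u$. With $\psi=\sC(\cdot,u)$, the function $g=K_+\psi-\mathbf 1_u$ vanishes above the real line, and
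\begin{equation}\label{adm}
g(j)+g(j+1)+z^2\big(\psi(j+1)-\psi(j)\big)=0\qquad(j\in\Z).
\end{equation}
This is what remains of Lemma \ref{L:ring} on a straight boundary after the ring is eliminated.

For $0<|\xi|<\pi$ put $s=\sin\xi$ and $\lambda=s-\sgn(s)\sqrt{1+s^2}$, so that $|\lambda|<1$. Let $\omega_l$ be $1$ for even $l$ and $i$ for odd $l$. The solutions of $K\psi=0$ with horizontal frequency $\xi$ are spanned by
\[
\psi_\xi(j+il)=e^{ij\xi}\omega_l\lambda^l
\]
and by the growing solution in which $\lambda$ is replaced by $-1/\lambda$. On $\psi_\xi$, the left side of \eqref{adm} equals $(1+e^{i\xi})D(\xi)e^{ij\xi}$, where
\[
D(\xi)=i\big(2s-\lambda+z^2\tan(\xi/2)\big),\qquad|D|\ge1 .
\]
Define $\sC_z=K^{-1}+\Theta_z$ by
\begin{equation}\label{explicit}
\Theta_z(v,u)=\frac1{2\pi}\int_{-\pi}^\pi\varrho(\xi)\,\psi_\xi(v)\overline{\psi_\xi(u)}\,d\xi,\qquad\varrho=\frac1D-\frac1{2i(s-\lambda)} .
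\end{equation}
Note that $|\varrho|\le1$. The kernel $\sC_z$ is real, antisymmetric and bounded, and it tends to zero along rows.

It is also admissible. Indeed, the Fourier transform of $K^{-1}(\cdot,u)$ on row $0$ is $\overline{\psi_\xi(u)}/(2i(s-\lambda))$, and on row $-1$ it is $-i\lambda$ times this. So \eqref{adm} reduces to $D\cdot(\varrho+1/(2i(s-\lambda)))=1$.

\begin{lemma}\label{L:uniq}
Suppose that the edge correlations of a probability measure are given by Kasteleyn's Pfaffian formula with a bounded admissible kernel $\sC$. Then $\sC=\sC_z$.
\end{lemma}

\begin{proof}
Each column of $\sC-\sC_z$ is a bounded solution $\psi$ of the homogeneous equations. Take the Fourier transform of each row, as a distribution. Away from $\xi\in\{0,\pi\}$, boundedness excludes the growing solution, and $D\ne0$ excludes $\psi_\xi$. So each row is a combination of $1$ and $(-1)^j$, and $\psi$ is $2\Z^2$-periodic.

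Equation \eqref{adm} leaves two solutions: $\psi_1=\mathbf 1_{l\text{ even}}$ and $\psi_2=(-1)^j\mathbf 1_{l\text{ odd}}$. By antisymmetry,
\[
\sC-\sC_z=c\,(\psi_1\otimes\psi_2-\psi_2\otimes\psi_1)
\]
for some $c\in\R$.

Let $uv$ and $u'v'$ be vertical edges with $u,u'\in2\Z$. The covariance of their indicators is
\[
\sC(u,v')\sC(v,u')-\sC(u,u')\sC(v,v'),
\]
which tends to $-c^2$ as $|u-u'|\to\infty$. If $c\neq0$, a sum of many well separated indicators would have negative variance. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:half}]
Let $\mu$ be the weak limit along polygons $\cG_n$. For fixed $\delta$, the variable $X$ depends on finitely many edges. Choose $n(\delta)$ so large that $\E e^{X-\E X}$ on $\cG_{n(\delta)}$ is within $\delta$ of its value under $\mu$, and that the rescaled polygons converge to $\H$. Theorem \ref{T:main} gives the first statement.

Next, we show that $A^{-1}$ is bounded uniformly over rectangles with $z_v\equiv z$ and $w_e\equiv1$. Two ring vertices $u,v$ lie on the outer face, so $|A^{-1}(u,v)|$ is the ratio of the partition functions without and with these vertices. Once they are removed, each cover of $\cG$ has at most one extension. So $|A^{-1}(u,v)|\le1$.

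Suppose that a column $\psi=A^{-1}(\cdot,u)$ is bounded on the ring. The equations at the $v_j^-$ bound it on $\partial\cG$, and the equations at the $v_j$ then bound it on the next layer. Further inside, $\psi$ is harmonic on each class, after subtracting $K^{-1}(\cdot,u)$ if $u\in V$. The maximum principle bounds $\psi$ everywhere. Apply this first to $u$ on the ring, and then, by antisymmetry, to $u\in V$.

Every subsequential limit of $A^{-1}$ is thus bounded and admissible. By Lemma \ref{L:uniq}, the measures on rectangles converge to the Pfaffian measure with kernel $\sC_z$.

Finally, $\mu_z$ is Pfaffian, and its coupling function is a pointwise limit of inverse Kasteleyn matrices \cite[Corollary 3.9]{BLQ}. This function is bounded away from the lowest rows by \cite[Proposition 3.4]{BLQ}. It is then bounded everywhere, since the Kasteleyn equation expresses each row through the next two.

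On $\Z^2\cap\overline\H$, the real Kasteleyn matrix of \cite[Section 2.2]{BLQ} is $K_+$ conjugated by $(-1)^j$. If $\phi_j$ denotes the value at their auxiliary vertex below $j+\frac12$, their boundary equations read
\[
g(j)=-z(\phi_j+\phi_{j-1}),\qquad\phi_{j+1}-\phi_{j-1}=z\big(\psi(j)+\psi(j+1)\big).
\]
Eliminating $\phi$ and conjugating by $(-1)^j$ gives \eqref{adm}. So the kernel of $\mu_z$ is $\sC_z$ as well.
\end{proof}

\subsection{The range of the monomer weight}

\begin{proof}[Proof of Theorem \ref{T:range}]
Pass to a subsequence along which $z^2\delta$ and $z^2/\delta$ converge in $[0,\infty]$. For $k>0$ put
\[
r_0(k)=\lim\frac{2-z^2\delta k}{2+z^2\delta k},\qquad r_\pi(k)=\lim\frac{2z^2-\delta k}{2z^2+\delta k}.
\]
For $\beta\in\{0,\pi\}$ we have $\varrho(\beta+\delta k)\to r_\beta(k)/(2i)$. Also $|\varrho|\le1$ and $|\lambda|\le e^{-c|\sin\xi|}$. Dominated convergence in \eqref{explicit} gives, locally uniformly in $\H\times\H$,
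\begin{equation}\label{Thetalim}
\delta^{-1}\Theta_z(v,u)=\frac1{2\pi}\Im\sum_{\beta\in\{0,\pi\}}\int_0^\infty r_\beta(k)\,\psi_{\beta,k}(v)\overline{\psi_{\beta,k}(u)}\,dk+o(1).
\end{equation}
Here $\psi_{\beta,k}(v)$ is $\bar\eta_ve^{ik\delta v}$ multiplied by $e^{-i\pi/8}$ for black $v$, and by $e^{i\beta}e^{i\pi/8}$ for white $v$. So Lemma \ref{L:cum} applies, and all moments of $(h^\delta,f)$ converge.

If $z^2/\delta\to\infty$ and $z^2\delta\to0$, then $r_0=r_\pi=1$, exactly as for $z=1$. The limiting cumulants are then those for $z=1$, and Corollary \ref{C:half} identifies them. This proves sufficiency.

For necessity we compute the limiting variance. Call a function \emph{chiral} if it equals $\bar\eta_vF(\delta v)$ at black vertices and $\bar\eta_vG(\delta v)$ at white vertices, with $F,G$ smooth. For chiral $\psi$ and $\psi'$,
\[
\delta\sum_v\psi'(v)B\psi(v)\to2\int a\,(F'G-G'F),\qquad\delta\sum_v\overline{\psi'(v)}B\psi(v)\to0 .
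\]
The second limit holds because $\eta_v^2$ has opposite signs on the two classes of each colour.

The leading term of $K^{-1}$ pairs chiral functions with chiral functions, and conjugates with conjugates. In contrast, \eqref{Thetalim} pairs chiral functions with conjugates. Hence $\tr(K^{-1}B\Theta_zB)\to0$.

Put $\hat f(k)=\int f(x)e^{ikx}$, where $x\in\H$ and the integral is with respect to area. Then $\hat f(k)=-2k\int a(x)e^{ikx}$. The limiting pairing of $\psi_{\beta,k}$ and $\psi_{\beta',k'}$ is $0$ if $\beta=\beta'$. Otherwise it has modulus $2|\hat f(k+k')|/(k+k')$. Inserting \eqref{Thetalim} into $-\frac12\tr(\Theta_zB)^2$ gives
\[
\kappa_2\to\sigma_\C^2(f)+\frac1{2\pi^2}\int_0^\infty\!\!\int_0^\infty r_0(k)r_\pi(k')\,\frac{|\hat f(k+k')|^2}{(k+k')^2}\,dk\,dk' .
\]
For $r_0=r_\pi=1$ this is $\sigma_\H^2(f)$. If one of the two conditions of the theorem fails, we can choose the subsequence so that $r_0(k)r_\pi(k')<1$ for all $k,k'>0$. Take $f$ with $\hat f\not\equiv0$. The limiting variance is then strictly less than $\sigma^2_\H(f)$. Since all moments are bounded, $(h^\delta,f)$ cannot converge in distribution to a Gaussian variable of variance $\sigma_\H^2(f)$.
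\end{proof}

\end{document}
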